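\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\h{\hbar}
\def\p{\partial}
\def\eps{\varepsilon}
\def\cL{\mathcal L}
\def\cD{\mathcal D}
\def\cR{\mathcal R}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\title[Optimal doubling for periodic elliptic equations]{Shifted Carleman estimates and optimal large-scale doubling inequalities for periodic elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Quantitative unique continuation is studied for elliptic equations with bounded measurable periodic coefficients. We prove Carleman estimates that measure the residual in a negative norm and remain valid until the length scale of the weight is comparable to the period. They imply that a solution with doubling ratio $M$ at one scale has doubling ratio at most $CM(\log M)^C\exp(C(\log M)^3/r^2)$ at every smaller scale $r\ge C\log M$. This answers a question of Armstrong, Kuusi and Smart, who obtained the bound $M^{C\log\log M}$ and asked whether $M^C$ is possible. We then deduce doubling inequalities at all scales and bounds for nodal sets, both uniform in the period. For smooth isotropic media the nodal bound is polynomial in $\log M$. Examples show that the exponential factor is optimal.
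\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$ and let $u$ be a real weak solution of the equation
\begin{equation}\label{eq:model}
\cL u:=-\div(A\nabla u)=0
\end{equation}
in a subset of $\R^d$, where $A$ is a measurable, symmetric and $\Z^d$-periodic matrix field with $\Lambda^{-1}I\le A\le\Lambda I$. Write $\bar A$ for the homogenized matrix, $E_r=\{x:x\cdot\bar A^{-1}x<r^2\}$ for its ellipsoids, and $\|\cdot\|_\Omega$ for the norm of $L^2(\Omega)$. The doubling ratio of $u$ at scale $r$ is
$$
\cD(r):=\|u\|_{E_{2r}}/\|u\|_{E_r}.
$$
The problem is to bound $\cD(r)$ for $r<R$, uniformly in $R$, given that $\cD(R)\le M$. Equivalently, one asks for a doubling inequality for $\div(A(x/\eps)\nabla)$ that is uniform in $\eps$. If $A$ is constant then $\cD(r)\le M$. Throughout the paper
$$
M\ge3,\qquad N:=\log M.
$$

A solution with this growth varies on the length $r/N$ near $\p E_r$, so the relevant parameter is the ratio of the period to this length,
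$$
\kappa:=N/r.
$$
When $\kappa$ is large no bound holds in general, because of Filonov's compactly supported eigenfunction \cite{Fil01}, see \cite{AKS21}. Our aim is to find the size of $\cD(r)$ in the whole regime of small $\kappa$.

A uniform doubling inequality, with implicit dependence on $M$, was first proved by Lin and Shen \cite{LS19}. Three-ball inequalities with polynomially and exponentially small errors were given in \cite{KZ21} and \cite{AKS23}, respectively, and Kenig, Zhu and Zhuge \cite{KZZ22} obtained explicit doubling and nodal estimates. The best result known to us is due to Armstrong, Kuusi and Smart \cite[Theorem 1.1]{AKS21}. For ellipsoids with a sufficiently large fixed ratio of radii, they bound the doubling ratio by $M^{C\log\log M}$ when $r\ge CN$. They also show that it essentially does not deteriorate when $r\ge CN^4$. They ask whether $M^{C\log\log M}$ is sharp or can be reduced to $M^C$. All these works approximate $u$ by harmonic functions or corrected polynomials. A Carleman-type inequality was obtained by compactness in \cite{Zha21}, for functions satisfying an additional growth condition.

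We take a different route, which comes from the finite element analysis of Burman, Nechita and Oksanen \cite{BNO20}. Their discrete solution satisfies the continuum equation up to a residual that is small only in a negative norm. They therefore lower the Sobolev indices in the Carleman estimate for the Laplacian, by the semiclassical argument of \cite{DKSU09}, and follow how the large parameter depends on the P\'eclet number. We treat a solution of \eqref{eq:model} in the same way, with the period in the role of the mesh size. For $r\ge CN^2$ the entire residual can be absorbed. At smaller scales we keep its leading part, a pseudodifferential operator of size $\kappa^2$, inside the commutator, and pay for it by convexifying the weight by the relative amount $\kappa^2$. Since $\kappa^2$ is summable over dyadic scales, no iterated logarithm appears. Convexified radial weights are used as in \cite{KT01}. The restriction to small $\kappa$ parallels the one in Carleman estimates for finite differences \cite{BHL10,FRRS21}.

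The main result is Theorem \ref{thm:doubling}, which states that
$$
\cD(r)\le CMN^C\exp(CN^3/r^2),\qquad CN\le r\le R.
$$
In particular $\cD(r)\le C_\delta M^{1+\delta}$ for $r\ge C\delta^{-1/2}N$ and $0<\delta\le1$. By Theorem \ref{thm:sharp} the exponential factor is optimal, so that, up to powers of $N$, monotonicity of $\cD$ persists down to the scale $N^{3/2}$ and no smaller power of $N$. Smaller scales are treated in Theorem \ref{thm:small}, and nodal sets in Theorem \ref{thm:nodal}.

\section{Stability estimates}\label{sec:stability}

This section contains two Carleman estimates, Proposition \ref{prop:far} for very large scales and Proposition \ref{prop:near} for the remaining ones. Lemma \ref{lem:3b} converts either of them into a doubling inequality. Unless stated otherwise, $C$ and $c$ are positive constants depending only on $d$ and $\Lambda$. We write $\|\cdot\|$ for the norm of $L^2(\R^d)$, $B(x,r)$ for Euclidean balls, and $B_r=B(0,r)$.

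In this section we make a linear change of variables so that $\bar A=I$ and $E_r=B_r$. The new ellipticity constant and the shape of the new period cell $Y$ are controlled by $\Lambda$. Averages over $Y$ are denoted by $\langle\cdot\rangle$. The correctors $\chi_j$ and the skew-symmetric flux correctors $\sigma_j$ are periodic $H^1_{\rm loc}$ functions of mean zero with
\begin{equation}\label{eq:corrector}
A(e_j+\nabla\chi_j)=e_j+\div\sigma_j.
\end{equation}
For a scalar equation they are bounded by $C$, as a consequence of the De Giorgi--Nash estimate, see \cite{She18}.

Given a large parameter $\nu$ and a radial weight $\Phi$, we set $k(x)=\nu/|x|$ and measure a right-hand side $f+\div F$ by
$$
\cR_\Phi(f,F):=\|k^{-2}e^\Phi f\|+\|k^{-1}e^\Phi F\|.
$$

\begin{proposition}\label{prop:far}
There are $K_1,C$ with the following property. Let $\nu\in\N+\frac12$, $\nu\ge d$, and $e^\Phi=|x|^{-\nu-d/2}$. If $u\in H^1(\R^d)$ has compact support in $\{|x|\ge K_1\nu^2\}$ and $\cL u=f+\div F$, then
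\begin{equation}\label{eq:carleman}
\|e^\Phi u\|\le C\nu\,\cR_\Phi(f,F).
\end{equation}
\end{proposition}

\begin{proof}
Let $g\in C_0^\infty(\R^d\setminus\{0\})$. We first find a solution of $\Delta G=g$ in $\R^d\setminus\{0\}$ with
\begin{equation}\label{eq:dual}
\sum_{j=0}^2\|k^{2-j}e^{-\Phi}\nabla^jG\|\le C\nu\|e^{-\Phi}g\|.
\end{equation}
Put $t=\log|x|$ and take $|x|^{\nu+d-2}G$ as the unknown. After a Fourier transform in $t$, the operator $|x|^2\Delta$ acts on spherical harmonics of degree $l$ as multiplication by
$$
(i\xi-\nu-d+2-l)(i\xi-\nu+l).
$$
Since $|l-\nu|\ge\frac12$, the modulus of this factor is at least $c\nu^{-1}(\nu+l+|\xi|)^2$. We divide by it, and \eqref{eq:dual} follows from Plancherel's theorem and $H^2$-regularity on the sphere.

We test the equation for $u$ with $\tilde G=G+\chi_j\p_jG$, summing over $j$. By \eqref{eq:corrector} and the skew-symmetry of $\sigma_j$,
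\begin{equation}\label{eq:residual}
\int ug\,dx=\int(F\cdot\nabla\tilde G-f\tilde G)\,dx+\int\nabla u\cdot(\chi_jA-\sigma_j)\nabla\p_jG\,dx.
\end{equation}
For $|x|\ge K_1\nu^2/2$ we have
\begin{equation}\label{eq:smallcorr}
k\,(|\chi_j|+|\sigma_j|)\le C/(K_1\nu).
\end{equation}
Testing the corrector equation with $\eta^2\chi_j$ gives $\|\eta\nabla\chi_j\|\le C(\|\eta\|+\|\chi_j\nabla\eta\|)$. We use this with $\eta=\theta ke^{-\Phi}\p_jG$, where $\theta$ is a cutoff supported in $\{|x|\ge K_1\nu^2/2\}$, equal to one on $\supp u$, and with $|\nabla\theta|\le C/|x|$. Together with \eqref{eq:dual} and \eqref{eq:smallcorr} it yields
$$
\|k^2e^{-\Phi}\tilde G\|_{\supp u}+\|ke^{-\Phi}\nabla\tilde G\|_{\supp u}\le C\nu\|e^{-\Phi}g\|,
$$
and the same bound holds on $\R^d$ for $\theta\tilde G$, which may replace $\tilde G$ in \eqref{eq:residual}. Taking the supremum over $g$, we get
$$
\|e^\Phi u\|\le C\nu\,\cR_\Phi(f,F)+CK_1^{-1}\|k^{-1}e^\Phi\nabla u\|.
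$$
The test function $k^{-2}e^{2\Phi}u$ gives $\|k^{-1}e^\Phi\nabla u\|\le C(\|e^\Phi u\|+\cR_\Phi(f,F))$. Hence the last term is absorbed when $K_1$ is large.
\end{proof}

To reach the scale $\nu$ we need correctors of all orders. We use their generating function, which is a variant of the lowest Bloch wave, cf.\ \cite{CV97,AKS23}. Products of complex vectors are bilinear.

\begin{lemma}[Cell problem]\label{lem:cell}
For $\zeta\in\C^d$ with $|\zeta|<c$ there are a periodic function $w_\zeta\in H^1(Y)$ of mean one and a number $p(\zeta)$, both holomorphic in $\zeta$, such that
\begin{equation}\label{eq:cell}
(\nabla+\zeta)\cdot A(\nabla+\zeta)w_\zeta=p(\zeta).
\end{equation}
Moreover $\|w_\zeta-1\|_{H^1(Y)}\le C|\zeta|$, and $p(\zeta)=\zeta\cdot\zeta+q(\zeta)$ with $|q(\zeta)|\le C|\zeta|^4$.
\end{lemma}

\begin{proof}
Let $a_\zeta(f,g)=\langle A(\nabla+\zeta)f\cdot(\nabla-\zeta)g\rangle$. For small $\zeta$, Poincar\'e's inequality gives $\re a_\zeta(f,\bar f)\ge c\|f\|_{H^1(Y)}^2$ for periodic $f$ of mean zero. So there is a unique $w_\zeta$ of mean one with $a_\zeta(w_\zeta,g)=0$ whenever $\langle g\rangle=0$, and it is bounded and holomorphic in $\zeta$. With $p(\zeta)=-a_\zeta(w_\zeta,1)$ we have $a_\zeta(w_\zeta,g)=-p(\zeta)\langle g\rangle$ for all periodic $g$, which is \eqref{eq:cell}.

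Expanding at $\zeta=0$ gives $w_\zeta=1+\zeta_j\chi_j+O(|\zeta|^2)$, and so $p(\zeta)=\zeta\cdot\zeta+O(|\zeta|^3)$. Since $A$ is symmetric, $a_\zeta(w_\zeta,w_{-\zeta})=a_{-\zeta}(w_{-\zeta},w_\zeta)$. Thus $p$ is even and has no cubic term.
\end{proof}

We now rescale so that the period is $\eps$. Let $0<\h\le1$, $\kappa=\eps/\h$, and let $\phi\in C_0^\infty(\R^d)$ be real. The conjugated operators are
$$
P=(\h\nabla-\nabla\phi)\cdot A(x/\eps)(\h\nabla-\nabla\phi),\qquad P_0=(\h\nabla-\nabla\phi)\cdot(\h\nabla-\nabla\phi),
$$
and the semiclassical Sobolev norms are $\|v\|_s=\|(1-\h^2\Delta)^{s/2}v\|$. We use the following facts on semiclassical pseudodifferential operators, see \cite{Zwo12} and \cite[Appendix B]{BNO20}. The class is closed under products and adjoints. The commutator of operators of orders $m$ and $m'$ is $O(\h)$ from $H^{s+m+m'-1}$ to $H^s$. An operator placed between two cutoffs with disjoint supports is $O(\h^\infty)$ between any two of these spaces.

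The next lemma says that the low frequencies of $v$ solve a perturbation of the conjugated Laplace equation, up to the $H^{-1}$-norm of $Pv$.

\begin{lemma}[Weak consistency]\label{lem:consistency}
Let $\vartheta\in C_0^\infty(\R^d)$ be real and $X=\vartheta(-i\h\nabla)$. For sufficiently small $\kappa$ there is a semiclassical operator $Q$ of order $-2$, with symbol bounds uniform in $\h$ and $\kappa$, such that
$$
\|X(P_0+\kappa^2Q)v\|\le C(\|Pv\|_{-1}+\h\|v\|_1),\qquad v\in H^1(\R^d).
$$
The constants, and the threshold for $\kappa$, depend also on $\vartheta$ and on bounds for the derivatives of $\phi$.
\end{lemma}

\begin{proof}
Take $\tilde\vartheta\in C_0^\infty(\R^d)$ equal to one on $\supp\vartheta$, and $R_0\ge1$ with $|\xi|+|\nabla\phi(x)|\le R_0$ for all $x$ and all $\xi\in\supp\tilde\vartheta$. Put $\zeta(x,\xi)=i\xi+\nabla\phi(x)$. Let $b(\zeta,y)$ be periodic in $y$ and holomorphic, with values in $L^2(Y)$, on the polydisc $\max_j|\zeta_j|\le2R_0$. We define
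$$
\Op[b]g(x)=(2\pi\h)^{-d}\int e^{ix\cdot\xi/\h}\,b(\zeta(x,\xi),x/\eps)\,\vartheta(\xi)\,\mathcal F_\h g(\xi)\,d\xi,
$$
where $\mathcal F_\h$ is the semiclassical Fourier transform. If $\kappa R_0\le1$, then
\begin{equation}\label{eq:opbound}
\|\Op[b]g\|\le C\sup_\zeta\|b(\zeta,\cdot)\|_Y\,\|g\|.
\end{equation}
Indeed, suppose that the ordinary Fourier transform of $G$ is supported in $B_{1/\eps}$. Sobolev's inequality on each cell gives, for periodic $b_0$,
$$
\|b_0(\cdot/\eps)G\|\le C\|b_0\|_Y\sum_{j\le d}\eps^j\|\nabla^jG\|\le C\|b_0\|_Y\|G\|.
$$
We write $b=\sum_\alpha b_\alpha(y)\zeta^\alpha$, expand $(i\xi+\nabla\phi)^\alpha$ by the binomial formula, and apply this bound to the functions $(\h\nabla)^\gamma Xg$. The term with index $\alpha$ contributes at most $CR_0^{|\alpha|}\|b_\alpha\|_Y\|g\|$, and Cauchy's estimates give \eqref{eq:opbound}.

Consider now
$$
W(\zeta,y)=w_{\kappa\zeta}(y),\qquad J=A(y)(\kappa^{-1}\nabla_y+\zeta)W,\qquad q_\kappa(\zeta)=\kappa^{-4}q(\kappa\zeta).
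$$
By Lemma \ref{lem:cell}, these functions and their $\zeta$-derivatives are bounded on the polydisc, uniformly for small $\kappa$, and
$$
(\kappa^{-1}\nabla_y+\zeta)\cdot J=\zeta\cdot\zeta+\kappa^2q_\kappa(\zeta).
$$
The chain rule gives
$$
(\h\p_j+\p_j\phi)\Op[b]=\Op[(\kappa^{-1}\p_{y_j}+\zeta_j)b]+\h\sum_l(\p_j\p_l\phi)\Op[\p_{\zeta_l}b].
$$
We apply it to $W$, which shows that $\|\Op[W]g\|_1\le C\|g\|$. We then apply it in divergence form to $J$, whose $y$-divergence is in $L^2(Y)$. The result is
\begin{align*}
P^*\Op[W]g={}&\Op[\zeta\cdot\zeta+\kappa^2q_\kappa]g+\h\sum_{j,l}(\p_j\p_l\phi)\Op[\p_{\zeta_l}J_j]g\\
&+\h(\h\nabla+\nabla\phi)\cdot\big(A(x/\eps)\,\nabla^2\phi\,\Op[\nabla_\zeta W]g\big).
\end{align*}
Here $\Op[\zeta\cdot\zeta]=(P_0^*-\h\Delta\phi)X$. Also $\Op[q_\kappa]=Q^*X$, where $Q^*$ is defined as the standard quantization of $\tilde\vartheta(\xi)q_\kappa(\zeta(x,\xi))$. By \eqref{eq:opbound},
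$$
\|P^*\Op[W]g-(P_0^*+\kappa^2Q^*)Xg\|_{-1}\le C\h\|g\|.
$$
The claim follows by pairing with $v$ and taking the supremum over $\|g\|=1$.
\end{proof}

We can now prove the shifted estimate on one annulus. The term $\kappa^2Q$ may be much larger than the gain $\sqrt{s\h}$ below, so it cannot be absorbed directly.

\begin{lemma}[Shifted estimate]\label{lem:local}
There are $K_0,C$ with the following property. Let $\varphi\in C^\infty([-2,2])$ satisfy
$$
|\varphi'+1|\le\tfrac12,\qquad|\varphi^{(j)}|\le2^j\ \ (j\ge2),\qquad\varphi''\ge s\ge K_0(\h+\kappa^2),
$$
and let $\phi=\varphi(\log|x|)$. Then every $v\in H^1(\R^d)$ supported in $\{|\log|x||\le1\}$ satisfies
$$
\sqrt{s\h}\,\|v\|_1\le C\|Pv\|_{-1}.
$$
\end{lemma}

\begin{proof}
Since $s\le4$, both $\h$ and $\kappa$ are small when $K_0$ is large. The constants below do not depend on $K_0$. We subtract $\varphi(0)$ and cut $\phi$ off outside $\{|\log|x||\le\frac74\}$, so that $\phi\in C_0^\infty(\R^d)$ with universal bounds.

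Pairing $Pv$ with $v$ gives $\|v\|_1\le C_0(\|v\|+\|Pv\|_{-1})$. This proves the claim if $\|Pv\|_{-1}\ge\|v\|$, so we may assume that
\begin{equation}\label{eq:energy}
\|v\|_1\le2C_0\|v\|.
\end{equation}
Fix $\vartheta$ with $0\le\vartheta\le1$ and $\vartheta=1$ on $B_{4C_0}$. Then $\|v-Xv\|\le\frac12\|v\|$. Let $\eta$ be a cutoff supported in $\{|\log|x||<\frac32\}$ and equal to one near $\{|\log|x||\le1\}$, and put $V=\eta Xv$. By pseudolocality $\|V-Xv\|_2\le C\h\|v\|$, so $\|V\|\ge\frac14\|v\|$. The commutator $[X,P_0+\kappa^2Q]$ is $O(\h)$ on $L^2$. Hence Lemma \ref{lem:consistency} gives
\begin{equation}\label{eq:upper}
\|(P_0+\kappa^2Q)V\|\le C(\|Pv\|_{-1}+\h\|v\|).
\end{equation}

For the lower bound, fix a real $\varrho\in C_0^\infty(\R^d)$ equal to $|x|$ on $\{|\log|x||\le2\}$, and set
$$
T_0=\varrho P_0\varrho,\qquad T=T_0+\kappa^2\varrho Q\varrho,\qquad z=V/|x|.
$$
The map $z\mapsto\tilde z=|x|^{d/2}z$ is unitary onto $L^2(\R\times S^{d-1})$, with $t=\log|x|$. Near $\supp z$ it transforms $T_0$ into $S+Z$, where
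$$
S=\h^2\big(\p_t^2+\Delta_{S^{d-1}}-\tfrac14(d-2)^2\big)+(\varphi')^2,\qquad Z=-\h(2\varphi'\p_t+\varphi'').
$$
The operator $S$ is symmetric, $Z$ is skew-symmetric, and
$$
[S,Z]=-4\h^3\p_t\varphi''\p_t+4\h(\varphi')^2\varphi''-\h^3\varphi^{(4)}.
$$
Therefore
$$
([T_0^*,T_0]z,z)=2([S,Z]\tilde z,\tilde z)\ge(2s\h-32\h^3)\|z\|^2.
$$
Every term of $[T^*,T]-[T_0^*,T_0]$ is $\kappa^2$ or $\kappa^4$ times a commutator that is $O(\h)$ on $L^2$. Thus, for large $K_0$,
$$
\|Tz\|^2\ge([T^*,T]z,z)\ge\h(2s-32\h^2-C\kappa^2)\|z\|^2\ge s\h\|z\|^2.
$$
Since $Tz=\varrho(P_0+\kappa^2Q)V$, the bound \eqref{eq:upper} implies
$$
\sqrt{s\h}\,\|v\|\le C\|Pv\|_{-1}+C\h\|v\|.
$$
The last term is absorbed because $s\ge K_0\h$, and \eqref{eq:energy} completes the proof.
\end{proof}

\begin{proposition}\label{prop:near}
There are $K_2,C$ with the following property. Let $\Psi$ be smooth on $[t_0-3,t_1+3]$ and satisfy there
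\begin{gather}
|\Psi'+\nu|\le\nu/2,\qquad|\Psi^{(j)}|\le2^j\nu\ \ (j\ge2),\qquad|\Psi'''|\le2\Psi'',\label{eq:weight}\\
\Psi''(t)\ge K_2(1+\nu^3e^{-2t}).\label{eq:convex}
\end{gather}
Put $\Phi=\Psi(\log|x|)$ and $b=\Psi''(\log|x|)$. If $u\in H^1(\R^d)$ is supported in $\{t_0\le\log|x|\le t_1\}$ and $\cL u=f+\div F$, then
$$
\big\|\sqrt b\,e^\Phi(|u|+k^{-1}|\nabla u|)\big\|\le C\nu\,\cR_\Phi(f,F).
$$
If $A=I$, then \eqref{eq:convex} may be replaced by $\Psi''\ge K_2$.
\end{proposition}

\begin{proof}
Suppose first that $u$ is supported in $\{|\log|x|-j|\le1\}$, where $j\in[t_0-1,t_1+1]$. We dilate by $e^{-j}$ and apply Lemma \ref{lem:local} to $v=e^\Phi u$, with
$$
\eps=e^{-j},\quad\h=1/\nu,\quad\kappa=\nu e^{-j},\quad\varphi(t)=\Psi(j+t)/\nu,\quad s=e^{-4}\Psi''(j)/\nu.
$$
Its hypotheses hold if $K_2\ge2e^4K_0$. When $A=I$, the operator $P$ does not depend on $\eps$, and we may instead use the lemma with any $\eps\le\h^{3/2}$. On the annulus, $k$ is comparable to $k_j=\nu e^{-j}$, and $\sqrt b/\nu$ is comparable to $\sqrt{s\h}$. In the dilated variables,
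$$
-Pv=k_j^{-2}e^\Phi f+(\h\nabla-\nabla\phi)\cdot(k_j^{-1}e^\Phi F).
$$
This proves the estimate when $u,f,F$ are supported in the annulus.

In general, we take a partition of unity $(\theta_j)_{j\in\Z}$ subordinate to these annuli, with $|\nabla\theta_j|\le Ck/\nu$, and note that
$$
\cL(\theta_ju)=\theta_jf-(F+A\nabla u)\cdot\nabla\theta_j+\div(\theta_jF-uA\nabla\theta_j).
$$
Summing the squares of the estimates for $\theta_ju$ gives the claim with the additional term $C\|e^\Phi(|u|+k^{-1}|\nabla u|)\|$ on the right, where $C$ does not depend on $K_2$. Since $b\ge K_2$, this term is absorbed for large $K_2$.
\end{proof}

The last step uses only the ellipticity of $A$. We write $\Phi(s)$ for the value of $\Phi$ on $\{|x|=s\}$.

\begin{lemma}[Three-ball inequality]\label{lem:3b}
Let $\nu\ge8$ and $0<r\le R$. Assume that $-2\nu\le s\Phi'(s)\le0$ on $[r/2,2R]$, and that \eqref{eq:carleman} holds for all functions supported in $\{r/2\le|x|\le2R\}$. There is $C_1$, depending also on the constant in \eqref{eq:carleman}, such that every solution $u\in L^2(B_{2R})$ of \eqref{eq:model} satisfies
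\begin{equation}\label{eq:3b}
e^{\Phi(s)}\|u\|_{B_s}\le C_1\nu\big(e^{\Phi(r)}\|u\|_{B_r}+e^{\Phi(2R)}\|u\|_{B_{2R}}\big),\qquad r\le s\le2R.
\end{equation}
If moreover $\|u\|_{B_{2R}}\le M\|u\|_{B_R}$ and $e^{\Phi(R)-\Phi(2R)}\ge2C_1\nu M$, then
$$
\|u\|_{B_{2r}}\le2C_1\nu\,e^{\Phi(r)-\Phi(2r)}\|u\|_{B_r}.
$$
\end{lemma}

\begin{proof}
Let $\theta$ be a radial cutoff with $|\nabla\theta|\le Ck$ that rises from zero to one in the shell $1-2/\nu\le|x|/r\le1-1/\nu$, and returns to zero in the corresponding shell for the radius $2R$. We apply \eqref{eq:carleman} to $\theta u$, with $f=-A\nabla u\cdot\nabla\theta$ and $F=-uA\nabla\theta$. On the two shells, $\Phi$ is within $C$ of $\Phi(r)$ and $\Phi(2R)$, respectively. By Caccioppoli's inequality, $\|e^\Phi\theta u\|$ is therefore bounded by the right-hand side of \eqref{eq:3b}. As $\Phi$ is nonincreasing, this proves \eqref{eq:3b} for $s\le2R(1-2/\nu)$. For larger $s$ the inequality is trivial.

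Under the additional assumptions, the second term on the right of \eqref{eq:3b} is at most $\frac12e^{\Phi(R)}\|u\|_{B_R}$. The choice $s=R$ shows that it does not exceed the first term, and we then take $s=2r$.
\end{proof}

\section{Doubling inequalities}

The proof of the main result has two steps:
\begin{enumerate}[(i)]
\item A power weight carries the doubling bound from the scale $R$ to the scale $CN^2$, with a loss that does not depend on $R$.
\item A convexified weight carries it from $CN^2$ to $CN$.
\end{enumerate}

\begin{theorem}[Large-scale doubling]\label{thm:doubling}
Let $u\in L^2(E_{2R})$ be a nonzero solution of \eqref{eq:model} with $\cD(R)\le M$. Then for $CN\le r\le R$,
\begin{equation}\label{eq:main}
\cD(r)\le CMN^C\exp(CN^3/r^2)
\end{equation}
and
\begin{equation}\label{eq:3e}
\|u\|_{E_r}\le CN^C\exp(CN^3/r^2)\,\|u\|_{E_{r/2}}^{1/2}\|u\|_{E_{2r}}^{1/2}.
\end{equation}
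In particular $\cD(r)\le M^C$. The constants depend only on $d$ and $\Lambda$.
\end{theorem}

\begin{proof}
We may assume that $\bar A=I$, and that $M$ exceeds any given constant, since increasing $M$ to that constant only changes $C$.

(i) Let $\nu_1\ge\max(d,8)$ be the least element of $\N+\frac12$ with $2^{\nu_1}\ge2C_1\nu_1M$. Then $\nu_1\le CN$ and $2^{\nu_1}\le CNM$. Proposition \ref{prop:far} and Lemma \ref{lem:3b} give
\begin{equation}\label{eq:stage1}
\cD(r)\le M':=CN^2M,\qquad2K_1\nu_1^2\le r\le R.
\end{equation}

(ii) Put $R'=\min(R,2K_1\nu_1^2)$, so that $\cD(R')\le M'$ and $R'\le N^3$. Define $\nu$ by $2^\nu=MN^{C_2}$, with $C_2$ to be chosen. For $M$ large in terms of $C_2$ we have $N\le\nu\le2N$. Consider the weight
$$
\Psi(t)=-\nu t+K_2(t^2+\nu^3e^{-2t}).
$$
It satisfies \eqref{eq:convex}. If $CN\le r\le R'$, with $C$ and $M$ large, it also satisfies \eqref{eq:weight} with $t_0=\log(r/2)$ and $t_1=\log(2R')$. Thus Proposition \ref{prop:near} gives \eqref{eq:carleman} on $\{r/2\le|x|\le2R'\}$. For $r\le s\le R'$,
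$$
2^\nu N^{-C}\le e^{\Phi(s)-\Phi(2s)}\le2^\nu\exp(K_2\nu^3/s^2),
$$
where $C$ does not depend on $C_2$. We fix $C_2$ so that the left-hand side is at least $2C_1\nu M'$. Lemma \ref{lem:3b} then yields \eqref{eq:main} for $CN\le r\le R'$.

Since $N^3/r^2\le N$, we have $\cD(r)\le M^C$. To prove \eqref{eq:3e}, we apply \eqref{eq:main} at the scale $r/2$, with $r$ in place of $R$ and $\max(3,\cD(r))$ in place of $M$. This gives $\cD(r/2)\le CN^C\exp(CN^3/r^2)\cD(r)$, which is \eqref{eq:3e}.
\end{proof}

The hypothesis in \cite{AKS21} is $\|u\|_{E_R}\le M\|u\|_{E_{\theta R}}$ for some $\theta(d,\Lambda)\le\frac12$, and it implies $\cD(R/2)\le M$. A bounded number of applications of \eqref{eq:main} therefore gives both estimates of \cite[Theorem 1.1]{AKS21} with the prefactor $M^C$.

\begin{remark}
Step (i) uses periodicity only through \eqref{eq:corrector} and \eqref{eq:smallcorr}. Let $A$ be any symmetric, uniformly elliptic field for which \eqref{eq:corrector} has solutions with $|\chi_j|+|\sigma_j|\le C(1+|x|)^{1-\gamma}$, where $0<\gamma\le1$. The same proof gives $\cD(r)\le CN^2M$ for $CN^{2/\gamma}\le r\le R$, with constants depending also on this bound.
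\end{remark}

For the rest of this section we use the original coordinates, and $u\in L^2(B_{2R})$ is a nonzero solution of \eqref{eq:model} with
\begin{equation}\label{eq:hyp}
\|u\|_{B_{2R}}\le M\|u\|_{B_R}.
\end{equation}
We write $\cD(x,r)=\|u\|_{B(x,2r)}/\|u\|_{B(x,r)}$.

\begin{corollary}\label{cor:balls}
There is $C_3\ge1$ such that for $x\in B_R$ and $C_3N\le r\le R/2$,
$$
\cD(x,r)\le M^{C_3},\qquad\|u\|_{B_{2R}}\le M^{C\log(R/r)}\|u\|_{B(x,r)}.
$$
\end{corollary}

\begin{proof}
Let $\rho=R/(2\sqrt\Lambda)$, so that $x+E_{2\rho}\subset B_{2R}$ for $x\in B_R$. Covering $B_R$ by a bounded number of translates of $E_\rho$, we find one $x\in B_R$ with
\begin{equation}\label{eq:chain}
\|u\|_{B_{2R}}\le M^C\|u\|_{x+E_\rho}.
\end{equation}
Whenever \eqref{eq:chain} holds, Theorem \ref{thm:doubling} centred at $x$ gives the same inequality for $x+E_{\rho/2}$, with a larger $C$. Hence \eqref{eq:chain} holds with any point of $x+E_{\rho/2}$ as the centre. After a bounded number of such steps it holds for all $x\in B_R$. Both claims now follow from Theorem \ref{thm:doubling} centred at $x$, because $E_{r/\sqrt\Lambda}\subset B_r\subset E_{r\sqrt\Lambda}$.
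\end{proof}

\subsection{Estimates below the minimal scale}

For Lipschitz coefficients, the bound $\exp(M^{C\log\log M})$ for the doubling ratio at all scales is given in \cite[Corollary 1.2]{AKS21}. We remove the iterated logarithm here as well. If $A$ is scalar, then \eqref{eq:model} is a convection--diffusion equation whose P\'eclet number at the scale $CN$ is at most $CN$. The cost of the remaining scales is then the factor $\exp(C\,Pe^2)$ found in \cite{BNO20}, see also \cite{Dav14}.

\begin{theorem}[Doubling at all scales]\label{thm:small}
Let $A$ be Lipschitz and assume \eqref{eq:hyp}. For $x\in B_R$ and $0<r\le R/2$,
$$
\log\cD(x,r)\le M^C.
$$
If $A=aI$ with a scalar function $a$, then $\log\cD(x,r)\le CN^2$. The constants depend also on the Lipschitz norm of $A$.
\end{theorem}

\begin{proof}
It suffices to treat $R\le4C_3N$. Otherwise Corollary \ref{cor:balls} covers $r\ge C_3N$, and it provides \eqref{eq:hyp} for the ball $B(x,2C_3N)$, with $M^{C_3}$ in place of $M$.

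We recall the classical doubling estimate for Lipschitz coefficients \cite{GL86,LM19}. If $u$ is a solution in $B(x,2s)$, $s\le1$ and $M_1\ge3$, then
\begin{equation}\label{eq:GL}
\cD(x,s)\le M_1\quad\Longrightarrow\quad\cD(x,r)\le M_1^C\quad\text{for }0<r\le s.
\end{equation}
We repeat the chain argument of Corollary \ref{cor:balls}, using \eqref{eq:GL} and balls of radius $s=\min(1,R/2)$. The initial covering has at most $CN^d$ balls. There are at most $CN$ steps, and each multiplies the exponent by $C$. Hence $\|u\|_{B_{2R}}\le\exp(M^C)\|u\|_{B(x,s)}$ for all $x\in B_R$. With \eqref{eq:GL} this proves the first claim. For $R\le2$ the number of steps is bounded, and the second claim follows too.

Now let $A=aI$ and $\rho=R/2\ge1$. We claim that for $x\in B_R$ and $N_1\ge1$,
\begin{equation}\label{eq:iso}
\log\cD(x,\rho)\le N_1\quad\Longrightarrow\quad\log\cD(x,r)\le C(N_1+N^2)\quad\text{for }0<r\le\rho.
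\end{equation}
Take $x$ as the origin and put $\beta=\nabla a/a$. The equation $\cL v=f+\div F$ can be written as
$$
-\Delta v=f/a+\beta\cdot(F/a+\nabla v)+\div(F/a).
$$
We apply Proposition \ref{prop:near} for the Laplacian on $\{1/2\le|x|\le2\rho\}$, with
$$
\Psi(t)=-\nu t+Ke^{2t},\qquad\nu=K'(N_1+N^2).
$$
Its hypotheses hold if first $K$ and then $K'$ are chosen large. The convective term contributes at most $C\||x|k^{-1}e^\Phi\nabla v\|$. It is absorbed for large $K$, since $\sqrt b=2\sqrt K|x|$. As $k^{-1}|\beta|\le C$, we obtain \eqref{eq:carleman} for $\cL$. We also have $e^{\Phi(\rho)-\Phi(2\rho)}\ge2^{\nu/2}\ge2C_1\nu e^{N_1}$ for large $K'$. Lemma \ref{lem:3b} gives \eqref{eq:iso} for $r\ge1$, and \eqref{eq:GL} extends it to $r<1$.

By \eqref{eq:iso}, a chain of boundedly many balls of radius $\rho$ shows that $\log\cD(x,\rho)\le CN^2$ for all $x\in B_R$. One more application of \eqref{eq:iso} finishes the proof.
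\end{proof}

\subsection{Nodal sets}

The uniform bounds for nodal sets in \cite{KZZ22,AKS21} grow faster than any power of $M$. We combine Theorem \ref{thm:small} with a count of the period cells in which $u$ vanishes. The count adapts the complexification argument of Donnelly and Fefferman \cite{DF88}. As in \cite{MS92,AKS23}, analyticity is replaced by the fact that the differences $\delta_ju=u(\cdot+e_j)-u$ are again solutions. Here $Y=[0,1]^d$ and $Y'=(-1,2)^d$.

\begin{lemma}\label{lem:zero}
Let $u$ be a solution of \eqref{eq:model} in a neighbourhood of $[-1,3]^d$ that vanishes at a point of $Y$. Then $\|u\|_{Y'}\le C\max_j\|\delta_ju\|_{Y'}$.
\end{lemma}

\begin{proof}
Denote the maximum by $\mu$. Take $\theta\in C_0^\infty(Y'')$, where $Y''=(-\frac12,\frac32)^d$, with $\sum_{n\in\Z^d}\theta(\cdot+n)=1$. Let $\tilde u=\sum_n(\theta u)(\cdot+n)$, which is periodic. Then
$$
u-\tilde u=\sum_n\theta(\cdot+n)\,\big(u-u(\cdot+n)\big).
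$$
Two points of a cube that differ by a lattice vector are joined by a lattice path in that cube. With Caccioppoli's inequality for $\delta_ju$, this gives $\|u-\tilde u\|_{Y'}+\|\nabla(u-\tilde u)\|_{Y''}\le C\mu$. By periodicity and the equation for $u$,
$$
\int_YA\nabla\tilde u\cdot\nabla\tilde u\,dx=\int A\nabla(\tilde u-u)\cdot\nabla\big(\theta(\tilde u-\langle\tilde u\rangle)\big)\,dx.
$$
Poincar\'e's inequality now implies $\|u-\langle\tilde u\rangle\|_{Y'}\le C\mu$. By local boundedness of solutions, $|u-\langle\tilde u\rangle|\le C\mu$ on $Y$. Since $u$ has a zero there, $|\langle\tilde u\rangle|\le C\mu$.
\end{proof}

\begin{theorem}[Nodal estimate]\label{thm:nodal}
Assume \eqref{eq:hyp} with $R\ge1$, and let $\mathcal Z=\{u=0\}\cap B_{R/2}$. Then $\mathcal Z$ meets at most $CNR^{d-1}$ of the cells $n+Y$, $n\in\Z^d$. If $A$ is smooth, then
$$
\mathcal H^{d-1}(\mathcal Z)\le M^CR^{d-1},
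$$
and if moreover $A=aI$, then $\mathcal H^{d-1}(\mathcal Z)\le CN^CR^{d-1}$. In the last two bounds $C$ depends on $A$.
\end{theorem}

\begin{proof}
The count is trivial if $R\le CN$, so we assume that $R/N$ is large. Let $m=\lfloor c_*R\rfloor$ with a small constant $c_*$. We cover $B_{R/2}$ by boundedly many cubes $n_0+[0,m]^d\subset B_R$, $n_0\in\Z^d$, and count the cells in one of them. Normalize $\|u\|_{B_{2R}}=R^{d/2}$, translate $n_0$ to the origin, and put $U(n)=u(n+\cdot)\in L^2(Y')$. By Corollary \ref{cor:balls}, $\|U(n_*)\|_{Y'}\ge M^{-C}$ for some $n_*\in\{0,\dots,m\}^d$.

For a solution $v$ in $B_s$ and $2\le h<s$, Caccioppoli's inequality gives $\|\delta_jv\|_{B_{s-h}}\le Ch^{-1}\|v\|_{B_s}$. We iterate this between $B_R$ and $B_{R/2}$ and use local boundedness to get
$$
\|\delta^\alpha U(0)\|_{Y'}\le C(C|\alpha|/R)^{|\alpha|},\qquad|\alpha|\le R/8.
$$
The Newton polynomial
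$$
\Pi(z)=\sum_{\alpha\in\{0,\dots,m\}^d}\binom z\alpha\delta^\alpha U(0),\qquad z\in\C^d,
$$
agrees with $U$ on $\{0,\dots,m\}^d$. Since $|\binom z\alpha|\le(|z|+m)^{|\alpha|}/\alpha!$, the terms with $|\alpha|=l$ contribute at most $C(C(|z|+m)/R)^l$. For small $c_*$ we thus have $\|\Pi(z)\|_{Y'}\le C$ when $|z|\le200\rho$, where $\rho=m\sqrt d$.

To reduce to a scalar function, let $\Gamma$ be a standard Gaussian vector in the real span of the coefficients of $\Pi$, and put $f(z)=\int_{Y'}\Pi(z)\Gamma\,dx$. The mean value inequality gives $\mathbb E\sup_{|z|\le100\rho}|f|^2\le C$. So, with probability at least $3/4$,
\begin{equation}\label{eq:good}
\sup_{|z|\le100\rho}|f(z)|\le M^C|f(n_*)|,\qquad f(n_*)\ne0.
\end{equation}
If $n\in\{0,\dots,m-1\}^d$ and $u$ has a zero in $n+Y$, then Lemma \ref{lem:zero} compares the variances of $f(n)$ and of some $\delta_jf(n)$. Hence, with probability at least $3/4$,
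\begin{equation}\label{eq:bad}
\max_j|\delta_jf(n)|\ge c_0|f(n)|,
\end{equation}
where $c_0=c_0(d,\Lambda)\in(0,1)$. Some realization of $f$ therefore satisfies \eqref{eq:good}, and satisfies \eqref{eq:bad} for at least half of these $n$. By Lemma \ref{lem:count} in Appendix \ref{app}, their number is at most $CNR^{d-1}$.

Finally we use Logunov's theorem \cite[Theorem 6.1]{Log18}. For a harmonic function on a smooth Riemannian manifold, the nodal measure in a small coordinate cube is bounded by a constant times a fixed power of the doubling index of the cube. This index is the supremum of the logarithmic growth of $\sup|u|$ over concentric balls, with a fixed ratio of radii, centred in the cube and of at most comparable size. The theorem applies to \eqref{eq:model} with the metric $(\det A)^{1/(d-2)}A^{-1}$, after adding a dummy variable if $d=2$. By periodicity its constants are the same in all cells. We split each cell meeting $\mathcal Z$ into boundedly many small cubes. For those meeting $\mathcal Z$, Theorem \ref{thm:small} and local boundedness bound the index by $M^C$, or by $CN^2$ if $A=aI$. Summing over the cubes gives the claim.
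\end{proof}

\begin{remark}
The count of cells is optimal, as $A=I$ and $u=\re(x_1+ix_2)^m$ show. We do not know whether the factor $N^C$ in Theorem \ref{thm:doubling} can be removed, or whether the bounds in Theorem \ref{thm:small} are sharp.
\end{remark}

\section{Examples}

We show that the exponential factor in \eqref{eq:main} is attained. We normalize $\bar A=I$ and denote by $q_4$ the quartic Taylor term of the function $q$ in Lemma \ref{lem:cell}. The condition we need is
\begin{equation}\label{eq:dispersion}
q_4(\zeta_0)\ne0\quad\text{for some }\zeta_0\in\C^d\text{ with }\zeta_0\cdot\zeta_0=0.
\end{equation}
It holds for the smooth laminate
$$
A=\operatorname{diag}(1,a(x_1),1,\dots,1),\qquad a(x_1)=1+\tfrac12\cos2\pi x_1.
$$
Indeed, here $w_\zeta=1+\zeta_2^2g(x_1)+O(|\zeta|^3)$, where $g''=1-a$ and $\langle g\rangle=0$. Averaging \eqref{eq:cell} gives $q_4(\zeta)=\langle ag\rangle\zeta_2^4=\langle(g')^2\rangle\zeta_2^4$.

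\begin{theorem}[Optimality]\label{thm:sharp}
Assume \eqref{eq:dispersion}. There are $C,c>0$, depending on $A$, such that for all $M\ge C$ and $r\ge CN$ there is a real solution of \eqref{eq:model} in $\R^d$ with $\cD(R)\le M$ for all large $R$, and
$$
\cD(r)\ge cMN^{-C}\exp(cN^3/r^2).
$$
\end{theorem}

\begin{proof}
After scaling $\zeta_0$ and making an orthogonal change of variables, $\zeta_0=e_1+ie_2$. Put $z=x_1+ix_2$ and $\zeta(t)=t\zeta_0+t^3\gamma\bar\zeta_0$. The equation $p(\zeta(t))=0$ reads $4\gamma+t^{-4}q(\zeta(t))=0$. By the implicit function theorem it has a holomorphic solution $\gamma(t)$ near $t=0$, with $\gamma_0:=\gamma(0)=-q_4(\zeta_0)/4\ne0$. By \eqref{eq:cell},
$$
\psi_t(x)=e^{tz+t^3\gamma(t)\bar z}\,w_{\zeta(t)}(x)
$$
is a complex solution of \eqref{eq:model}. Local boundedness shows that $\psi_t(x)$ is holomorphic in $t$ for each $x$, and that $w_{\zeta(t)}=1+O(|t|)$ uniformly in $x$.

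Let $m$ be the largest integer with $2^{m+d}\le M$, let $\kappa=m/r$, and define
$$
u(x)=\frac1{2\pi i}\oint t^{-m-1}\exp(-\gamma_0r^2t^4/m)\,\psi_t(x)\,dt,
$$
where the integral is over a small circle around zero. Computing the residue, we find $u=z^m/m!+O(|x|^{m-1})$ as $|x|\to\infty$. The doubling ratios of the real and imaginary parts of $u$ therefore tend to $2^{m+d/2}<M$.

If $|z|\le r/2$, we integrate over $|t|=\kappa$ and obtain, for small $\kappa$,
\begin{equation}\label{eq:inner}
|u|\le C(r/m)^me^{m/2+Cm\kappa^2}\le C(er/m)^m.
\end{equation}
If $r/2\le|z|\le2r$, the substitution $t=ms/z$ gives
$$
u=\Big(\frac zm\Big)^m\frac1{2\pi i}\oint e^{mS(s)}w_{\zeta(t)}\frac{ds}s,\qquad S(s)=s-\log s+\kappa^2H(s),
$$
where
$$
H(s)=r^2z^{-4}\big(\gamma(ms/z)|z|^2s^3-\gamma_0r^2s^4\big)
$$
is holomorphic and uniformly bounded for $|s|\le2$. Thus $S$ has a critical point $s_*=1+O(\kappa^2)$, with $S(s_*)=1+\kappa^2H(1)+O(\kappa^4)$. On the circle $s=s_*e^{i\theta}$, $|\theta|\le\pi$, the function $S$ differs from $e^{i\theta}-i\theta$ by $O(\kappa^2)$ in $C^3$. Hence $\re(S(s)-S(s_*))\le-c\theta^2$ there, and Laplace's method gives, uniformly,
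$$
u=(z/m)^me^{mS(s_*)}(2\pi m)^{-1/2}\big(1+O(\kappa+m^{-1/2})\big).
$$
Consequently
\begin{equation}\label{eq:asymptotic}
\log|u|=m\log\frac{e|z|}m-\frac12\log m+m\kappa^2\re\frac{\gamma_0r^2(|z|^2-r^2)}{z^4}+O(1+m\kappa^3).
\end{equation}

For $r/2\le|z|\le r$ we have $\log(|z|/r)+C\kappa^2(1-|z|/r)\le0$. So \eqref{eq:inner} and \eqref{eq:asymptotic} give $|u|\le C(er/m)^me^{Cm\kappa^3}$ in $B_r$. On the other hand, consider the set defined by
$$
1-\frac2m\le\frac{|z|}{2r}\le1-\frac1m,\qquad\re\frac{\gamma_0}{z^4}\ge\frac{|\gamma_0|}{2|z|^4},\qquad|(x_3,\dots,x_d)|\le\frac rm.
$$
It lies in $B_{2r}$ and has measure at least $cr^dm^{1-d}$. On this set, $|u|\ge cm^{-1/2}2^m(er/m)^me^{cm\kappa^2}$. For small $\kappa$ we conclude that
$$
\|u\|_{B_{2r}}\ge cm^{-C}2^me^{cm\kappa^2}\|u\|_{B_r}.
$$
The real or the imaginary part of $u$ satisfies the same inequality, and $m\kappa^2\ge cN^3/r^2$.
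\end{proof}

\appendix
\section{}\label{app}

We prove the estimate for holomorphic functions used in Theorem \ref{thm:nodal}.

\begin{lemma}\label{lem:count}
Let $\rho,N\ge1$ and $0<c_0<1$. Let $f$ be holomorphic with $|f|\le1$ in $\{z\in\C^d:|z|<100\rho\}$, and let $|f(x_*)|\ge e^{-N}$ for a real point $x_*$ with $|x_*|\le\rho$. Then at most $CN\rho^{d-1}$ points $n\in\Z^d$ with $|n|\le\rho$ satisfy \eqref{eq:bad}, where $C=C(d,c_0)$.
\end{lemma}

\begin{proof}
We first restrict $f$ to lines. Let $x_0\in B_{3\rho}$ with $f(x_0)\ne0$, let $e\in S^{d-1}$, and put $g(t)=f(x_0+te)$ and $\mu=1-\log|f(x_0)|$. By Jensen's formula, $g$ has at most $C\mu$ zeros $a_l$ in $\{|t|\le30\rho\}$. The maximum principle and Harnack's inequality then give
\begin{equation}\label{eq:factor}
g(t)=e^{h(t)}\prod_l\frac{t-a_l}\rho,\qquad|\re h|+\rho|h'|\le C\mu\quad\text{for }|t|\le10\rho.
\end{equation}
Taking $x_0=x_*$ and integrating in polar coordinates, we obtain
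\begin{equation}\label{eq:logint}
\int_{B_{3\rho}}\log\frac1{|f|}\,dx\le CN\rho^d.
\end{equation}

Let $c_1=c_0/4$, and let $\Omega$ be the set of $x\in B_{2\rho}$ with $f(x)\ne0$ and
$$
\max_{y\in\R^d,\ |y|\le2}|f(x+y)/f(x)-1|\ge c_1.
$$
If $n$ satisfies \eqref{eq:bad}, then almost every point of $B(n,1)$ belongs to $\Omega$. It is thus enough to show that $|\Omega|\le CN\rho^{d-1}$.

For $x\in\Omega$, expand $f(x+y)/f(x)-1=\sum_{j\ge1}f_j(y)$ into homogeneous polynomials. For some $j$ we have $\max_{S^{d-1}}|f_j|\ge c_14^{-j}$. By the Remez inequality \cite{BG73}, the maximum of a polynomial of degree $j$ on the unit ball is at most $C^j$ times its supremum on any subset of half the measure. Hence there is $L=L(d)\ge1$ such that $|f_j(e)|\ge c_1L^{-j}$ on at least half of the sphere. For these directions, Cauchy's estimate gives
\begin{equation}\label{eq:line}
\max_{\tau\in\C,\ |\tau|\le L}|f(x+\tau e)/f(x)-1|\ge c_1.
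\end{equation}
Here we assume $\rho\ge L$, since otherwise the lemma is trivial.

Fix a line $\ell$ with direction $e$ that meets $B_{2\rho}$ and on which $f\not\equiv0$. We can choose $x_0\in\ell\cap B_{3\rho}$ so that
\begin{equation}\label{eq:mu}
\mu\le1+\rho^{-1}\int_{\ell\cap B_{3\rho}}\log\frac1{|f|}\,ds.
\end{equation}
We claim that the points of $\ell\cap B_{2\rho}$ satisfying \eqref{eq:line} have length at most $C\mu$. Let $\lambda$ be a small constant. The claim is trivial if $\mu\ge\lambda\rho$, so assume $\mu<\lambda\rho$. Outside a set of $t\in\R$ of measure $C\mu/\lambda$,
$$
\Big|\sum_l\frac1{t-a_l}\Big|\le\lambda,\qquad\sum_l\frac1{|t-a_l|^2}\le\lambda^2.
$$
For the first bound, the imaginary part of each term is a Poisson kernel up to sign, and the real part is the Hilbert transform of a measure of mass $\pi$, so the weak type $(1,1)$ inequality applies. For the second, we remove the intervals $|t-\re a_l|\le1/\lambda$ and use Chebyshev's inequality. At the remaining points with $|t|\le5\rho$, \eqref{eq:factor} gives $|g(t+\tau)/g(t)-1|\le CL\lambda<c_1$ for $|\tau|\le L$, if $\lambda$ is small. This proves the claim.

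We integrate this bound over all lines with direction $e$, using \eqref{eq:mu} and \eqref{eq:logint}, and then average over $e$. This gives $\frac12|\Omega|\le CN\rho^{d-1}$.
\end{proof}

\begin{thebibliography}{DKSU09}

\bibitem[AKS21]{AKS21} S. Armstrong, T. Kuusi and C. Smart. Optimal unique continuation for periodic elliptic equations on large scales. arXiv:2107.14248, 2021.

\bibitem[AKS23]{AKS23} S. Armstrong, T. Kuusi and C. Smart. Large-scale analyticity and unique continuation for periodic elliptic equations. \emph{Comm. Pure Appl. Math.}, 76, 2023. arXiv:2005.01199.

\bibitem[BG73]{BG73} Yu. Brudnyi and M. Ganzburg. On an extremal problem for polynomials in $n$ variables. \emph{Math. USSR-Izv.}, 7, 1973.

\bibitem[BHL10]{BHL10} F. Boyer, F. Hubert and J. Le Rousseau. Discrete Carleman estimates for elliptic operators in arbitrary dimension and applications. \emph{SIAM J. Control Optim.}, 48, 2010.

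\bibitem[BNO20]{BNO20} E. Burman, M. Nechita and L. Oksanen. A stabilized finite element method for inverse problems subject to the convection--diffusion equation. I: diffusion-dominated regime. \emph{Numer. Math.}, 144, 2020. arXiv:1811.00431.

\bibitem[CV97]{CV97} C. Conca and M. Vanninathan. Homogenization of periodic structures via Bloch decomposition. \emph{SIAM J. Appl. Math.}, 57, 1997.

\bibitem[Dav14]{Dav14} B. Davey. Some quantitative unique continuation results for eigenfunctions of the magnetic Schr\"odinger operator. \emph{Comm. Partial Differential Equations}, 39, 2014.

\bibitem[DF88]{DF88} H. Donnelly and C. Fefferman. Nodal sets of eigenfunctions on Riemannian manifolds. \emph{Invent. Math.}, 93, 1988.

\bibitem[DKSU09]{DKSU09} D. Dos Santos Ferreira, C. Kenig, M. Salo and G. Uhlmann. Limiting Carleman weights and anisotropic inverse problems. \emph{Invent. Math.}, 178, 2009.

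\bibitem[Fil01]{Fil01} N. Filonov. Second-order elliptic equation of divergence form having a compactly supported solution. \emph{J. Math. Sci.}, 106, 2001.

\bibitem[FRRS21]{FRRS21} A. Fern\'andez-Bertolin, L. Roncal, A. R\"uland and D. Stan. Discrete Carleman estimates and three balls inequalities. \emph{Calc. Var. Partial Differential Equations}, 60, 2021.

\bibitem[GL86]{GL86} N. Garofalo and F.-H. Lin. Monotonicity properties of variational integrals, $A_p$ weights and unique continuation. \emph{Indiana Univ. Math. J.}, 35, 1986.

\bibitem[KT01]{KT01} H. Koch and D. Tataru. Carleman estimates and unique continuation for second-order elliptic equations with nonsmooth coefficients. \emph{Comm. Pure Appl. Math.}, 54, 2001.

\bibitem[KZ21]{KZ21} C. Kenig and J. Zhu. Propagation of smallness in elliptic periodic homogenization. \emph{SIAM J. Math. Anal.}, 53, 2021.

\bibitem[KZZ22]{KZZ22} C. Kenig, J. Zhu and J. Zhuge. Doubling inequalities and nodal sets in periodic elliptic homogenization. \emph{Comm. Partial Differential Equations}, 47, 2022.

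\bibitem[LM19]{LM19} A. Logunov and E. Malinnikova. Lecture notes on quantitative unique continuation for solutions of second order elliptic equations. arXiv:1903.10619, 2019.

\bibitem[Log18]{Log18} A. Logunov. Nodal sets of Laplace eigenfunctions: polynomial upper estimates of the Hausdorff measure. \emph{Ann. of Math.}, 187, 2018.

\bibitem[LS19]{LS19} F. Lin and Z. Shen. Nodal sets and doubling conditions in elliptic homogenization. \emph{Acta Math. Sin. (Engl. Ser.)}, 35, 2019.

\bibitem[MS92]{MS92} J. Moser and M. Struwe. On a Liouville-type theorem for linear and nonlinear elliptic differential equations on a torus. \emph{Bol. Soc. Brasil. Mat.}, 23, 1992.

\bibitem[She18]{She18} Z. Shen. \emph{Periodic Homogenization of Elliptic Systems}. Birkh\"auser, 2018.

\bibitem[Zha21]{Zha21} Y. Zhang. A Carleman-type inequality in elliptic periodic homogenization. arXiv:2102.06891, 2021.

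\bibitem[Zwo12]{Zwo12} M. Zworski. \emph{Semiclassical Analysis}. American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
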